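\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CutP}{\mathrm{CUT}^\square}
\newcommand{\CorP}{\mathrm{COR}^\square}
\newcommand{\Bell}{\mathcal{B}^\square}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\eps}{\varepsilon}

\title{The number of facets of the cut polytope\\
and of tight Bell inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract:}
We prove that the cut polytope $\CutP_n$ has $n^{(3/4+o(1))n^2}$ facets.
In terms of the dimension $d$ this number is $d^{(3/4+o(1))d}$.
This solves Ziegler's problem of proving a lower bound $d^{cd}$, and
identifies $3/4$ as the supremum of the admissible constants $c$.
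We also prove that the largest integer coefficient needed in a facet is
$d^{(1/2+o(1))d}$, which matches the Hadamard bound for arbitrary
0/1-polytopes.
The method applies to Bell inequalities with any fixed number $k\ge2$ of
parties and any fixed number $v\ge2$ of outcomes.
As the number of measurements grows, the Bell polytope of dimension $d$
has $d^{((k+1)/(2k)+o(1))d}$ facets, and the largest coefficient is again
$d^{(1/2+o(1))d}$.
\end{quote}

\section{Introduction}

The facets of the cut polytope $\CutP_n$ are studied in combinatorial
optimization, in the theory of metric embeddings and in quantum
theory~\cite{DL}.
Their number is $56$, $368$, $116{,}764$ and $217{,}093{,}472$ for
$n=5,6,7,8$.
On the basis of such data, Ziegler~\cite[Section~4.3]{Zie} asked for a
proof that there are more than $d^{cd}$ facets for some $c>0$, where
$d=\binom n2$ is the dimension.
Many classes of facets are known.
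For example, Avis and Ito~\cite{AI} extended the Grishukhin inequality to
a class $I(G,H)$ of $2^{\Theta(n^2)}$ facets indexed by pairs of graphs.
However, we know of no earlier lower bound that is superexponential
in~$d$.

More is known when the 0/1-polytope may be chosen freely.
Fleiner, Kaibel and Rote~\cite{FKR} proved the upper bound $O((d-2)!)$ on
the number of facets.
B\'ar\'any and P\'or~\cite{BP} obtained superexponentially many facets
from random polytopes, and Castillo and Ferroni~\cite{CF} recently
constructed 0/1-polytopes with $(d-O(\log d))!$ facets.
The matrices of Alon and V\~u~\cite{AV}, which build on work of
H{\aa}stad~\cite{Has}, give 0/1-polytopes with facet coefficients of size
$d^{(1/2+o(1))d}$.
None of these lower bounds applies to the cut polytope.

The same questions arise for Bell inequalities.
The classical correlations among $k$ parties, each having $m$
measurements with $v$ outcomes, form a polytope $\Bell(k,m,v)$, whose
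facets are the \emph{tight Bell inequalities}.
For $k=v=2$, large classes of them come from $\CutP_n$ by triangular
elimination~\cite{AIIS}, and this is how Avis and Ito~\cite{AI} proved
that the $\mathrm I_{mm22}$ inequalities of Collins and Gisin~\cite{CG}
are tight.
The question of their total number is discussed by Werner and
Wolf~\cite[Section~8.2]{WW}.

We determine the leading exponent in each of these problems.
Let $f(P)$ be the number of facets of $P$, and let $\Lambda(P)$ be the
largest absolute value of an entry of a primitive integer normal vector of
a facet.
We will prove that
\begin{align*}
 \log f(\CutP_n)&=\tfrac34n^2\log n+O\bigl(n^2(\log\log n)^2\bigr),\\
 \log\Lambda(\CutP_n)&=\tfrac12n^2\log n+O\bigl(n^2(\log\log n)^2\bigr),
\end{align*}
together with the corresponding formulas for $\Bell(k,m,v)$.
In particular, two parties with $m$ binary measurements each have
$m^{(3/2+o(1))m^2}$ tight Bell inequalities.

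The upper bounds follow from standard estimates of volumes and
determinants, so the work is in the lower bounds.
We set aside a vanishing fraction of the nodes to simulate a Boolean
circuit.
We show that any coefficient vector on the other nodes which is determined
by constraints that the circuit recognizes can be lifted to a facet.
We then construct many such vectors.
For two parties there are about $m^{3/2}$ choices per coefficient.
A factor $m$ comes from permutations, through the layers of the cube as in
Castillo and Ferroni~\cite{CF}.
A further factor $\sqrt m$ comes from the leading coefficients of Boolean
functions on nested sets of variables, the structure behind the
constructions in~\cite{Has,AV}.
Finally, induced matchings of the kind found by Alon, Moitra and
Sudakov~\cite{AMS} allow one small circuit to control almost all the
coefficients.

Section~\ref{sect:prelim} fixes notation and gives the upper bounds.
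Section~\ref{sect:lift} proves the lifting theorem.
Section~\ref{sect:array} constructs the arrays from which our inequalities
are assembled, and Section~\ref{sect:lower} assembles them and proves the
lower bounds.
Section~\ref{sect:main} states the main theorems and their consequences.
A count of circuit gates is left to the appendix.

\section{Preliminaries}\label{sect:prelim}

Logarithms are to base two, and $[n]=\{1,\dots,n\}$.
The integers $k,v\ge2$ are fixed, and implied constants may depend on
them.

\subsection{Cut polytopes and Bell inequalities}

\paragraph*{Cut and correlation polytopes}
For a graph $G$, the polytope $\CutP(G)$ is the convex hull of the
incidence vectors of the cuts of $G$, and $\CutP_n=\CutP(\K_n)$.
The correlation polytope $\CorP(G)$ has a coordinate $p_u$ for each node
and $p_{uu'}$ for each edge.
Its vertices are given by $p_u=x_u$ and $p_{uu'}=x_ux_{u'}$, where all
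$x_u\in\{0,1\}$.
Let $\nabla G$ be $G$ with a new node $\Z$ joined to all other nodes, and
denote the coordinates of $\CutP(\nabla G)$ by $\delta$.
The \emph{covariance mapping}
\begin{equation}\label{eq:cov}
 p_u=\delta_{\Z u},\qquad
 p_{uu'}=\tfrac12(\delta_{\Z u}+\delta_{\Z u'}-\delta_{uu'})
\end{equation}
is a linear isomorphism from $\CutP(\nabla G)$ to $\CorP(G)$~\cite{DL}.
In particular, $\CutP_{m+1}$ is isomorphic to $\CorP(\K_m)$.

\paragraph*{Bell polytopes}
Each of $k$ parties has $m$ measurements with outcomes $0,\dots,v-1$.
We introduce a 0/1 \emph{variable} $x_u$ for each nonzero outcome of each
measurement.
An \emph{assignment} gives the value $1$ to at most one variable of each
measurement.
A \emph{monomial} is a nonempty product of variables that belong to
different parties.
In the coordinates of~\cite{CG}, the polytope $\Bell(k,m,v)$ is the convex
hull, over all assignments, of the vectors listing the values of the
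monomials.
The monomials and the constant $1$ are linearly independent functions.
Hence the polytope has full dimension $d=((v-1)m+1)^k-1$.
Note that $\Bell(2,m,2)=\CorP(\K_{m,m})$.

\paragraph*{Forms}
In Sections~\ref{sect:lift} and~\ref{sect:lower}, $P$ is either
$\Bell(k,m,v)$ or $\CorP(\K_m)$, and $d=\Theta(m^k)$ is its dimension.
For $\CorP(\K_m)$ we put $k=v=2$, regard each node as a measurement with
one variable, and take all products of one or two distinct variables as
monomials.

A \emph{form} is a linear combination of the monomials and $1$.
Valid inequalities of $P$ are the forms that are nonnegative on all
assignments.
Since $P$ is full-dimensional, these forms make up a pointed polyhedral
cone whose extreme rays correspond to the facets.
Thus every nonzero valid form is a sum of facet-inducing forms.

\subsection{Upper bounds}

We use Urysohn's inequality in the following form
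(see~\cite[Chapter~1]{Pis}).
There is an absolute constant $C_0$ such that, for every convex body
$R\subseteq\RR^d$ and a standard Gaussian vector $g$,
\[
 \operatorname{vol}(R)^{1/d}\le\frac{C_0}{d}\,
 \mathbb E\max_{z\in R}\langle g,z\rangle .
\]
Bounding the number of facets by a volume goes back to B\'ar\'any
(see~\cite{Zie}), and the second bound below is classical.

\begin{prop}\label{prop:upper}
A full-dimensional 0/1-polytope $P\subseteq\RR^d$ with $N$ vertices
satisfies $f(P)\le\bigl(O(\sqrt{d\log N})\bigr)^d$ and
$\Lambda(P)\le d^{d/2}$.
\end{prop}

\begin{proof}
Choose $d$ affinely independent vertices of each facet.
Their average lies in the relative interior of the facet, so different
facets give different sums.
These sums are integer points of $dP$.
Hence $f(P)\le\operatorname{vol}(R)$, where $R=dP+[0,1]^d$.
The vertices of $P$ have norm at most $\sqrt d$, so
$\mathbb E\max_{z\in R}\langle g,z\rangle\le d\sqrt{2d\ln N}+d$.
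Urysohn's inequality gives the first bound.

The $d-1$ differences between one chosen vertex and the others form a
matrix with entries $0,\pm1$.
Its signed maximal minors form an integer normal vector of the facet.
Hadamard's inequality gives the second bound.
\end{proof}

\section{Rigid vectors: A lifting theorem}\label{sect:lift}

It is known that Boolean computations can be encoded by faces of cut
polytopes, so that other combinatorial polytopes become projections of
faces~\cite{Mak}.
This is not enough for counting facets, because a projection can have far
more facets than the original polytope.
In this section we give an encoding that also controls the coefficients of
the auxiliary variables.

Let $G$ be a $k$-uniform hypergraph, whose nodes we call \emph{groups}.
Each group is a rectangular array of \emph{cells}.
Different groups have disjoint sets of rows and disjoint sets of columns.
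Let $H$ be the family of all $k$-sets of cells obtained by choosing an edge
of $G$ and one cell from each of its groups.

A \emph{test} is a tuple $\tau=(I_1,\dots,I_k,Z)$, where the $I_i$ are
disjoint sets of rows and $Z$ is a set of columns, such that:
\begin{enumerate}[(a)]
\item each group has at most one row in $I_1\cup\dots\cup I_k$;
\item if all groups of an edge of $G$ have such a row, then these $k$ rows
 lie in $k$ different sets $I_i$.
\end{enumerate}
Let $X_i$ be the set of cells whose row is in $I_i$ and whose column is in
$Z$.
For $A\in\RR^H$, the \emph{value} of the test is
\[
 A(\tau)=\sum_{\sigma\in H,\ \sigma\subseteq X_1\cup\dots\cup X_k}A_\sigma .
\]
By (b), every $\sigma$ in this sum has one cell in each $X_i$.
The test is \emph{null} if the sum has no terms.

Let $\Omega$ be a family of tests.
A \emph{root} of $A$ is a test $\tau\in\Omega$ with $A(\tau)=0$.
A nonzero vector $A$ is \emph{rigid} for $\Omega$ if $A(\tau)\ge0$ for all
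$\tau\in\Omega$, and every vector of $\RR^H$ that vanishes on all the
roots of $A$ is a multiple of $A$.

We say that $\Omega$ has \emph{complexity at most $s$} if there is a
circuit of binary AND gates and NOT gates, with at most $s$ inputs and
gates in total, that has the following property.
Its inputs are the incidence vectors of $I_1,\dots,I_k,Z$ and some witness
bits, and it accepts for some value of the witness if and only if the
tuple belongs to $\Omega$.
The circuit reads rows and columns only, so $s$ can be much smaller than
the number of cells.

A \emph{placement} of $G$ in $P$ identifies the cells with distinct
variables of $P$, subject to two conditions.
First, $x_\sigma=\prod_{u\in\sigma}x_u$ is a monomial for every
$\sigma\in H$.
Second, any two cells that belong to one measurement lie in different rows
of one group.
A measurement is \emph{free} if it contains no cell.

\begin{thm}\label{thm:lift}
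There is a constant $C_1=C_1(k)$ with the following property.
Let $\Omega$ have complexity at most $s$.
Suppose that $G$ is placed in $P$ so that each party has at least
$C_1(s+|E(G)|)$ free measurements (for $\CorP(\K_m)$, so that this many
nodes are free).
Then for every vector $A$ that is rigid for $\Omega$, there is a
facet-inducing form of $P$ in which $x_\sigma$ has coefficient $A_\sigma$
for all $\sigma\in H$.
\end{thm}

\begin{proof}
First we add all null tests to $\Omega$, which does not affect rigidity.
Disjointness of the $I_i$ and condition (a) can be checked with $O(s)$
gates.
Condition (b) and nullity depend only on which of $I_1,\dots,I_k,Z$ meet
each group.
Hence the enlarged family has a circuit of size $O(s+|E(G)|)$.

Next we define a face of $P$.
We take an auxiliary variable for each input and each gate of the circuit.
We also take \emph{switches} $a_1,\dots,a_k$, and variables $s_\rho$ and
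$s_{\rho,i}$ for each row $\rho$ and each $i\in[k]$.
We require that the gates compute correctly, that the output is $1$, and
that
\begin{equation}\label{eq:switch}
 s_{\rho,i}=a_i\,[\rho\in I_i],\qquad
 s_\rho=\sum_i s_{\rho,i},\qquad
 x_u=s_{\mathrm{row}(u)}\,[\mathrm{column}(u)\in Z]
\end{equation}
for all rows $\rho$ and cells $u$.
Here the brackets denote input variables of the circuit.

Each requirement is either a linear equation or an equation $z=z'z''$.
To a linear equation we associate the square of the difference of its
sides.
To $z=z'z''$ we associate Rosenberg's penalty~\cite{Ros}
\[
 z'z''-2zz'-2zz''+3z .
\]
On 0/1 values, each of these is a nonnegative integer that is zero exactly
when the requirement holds.
Let $Q_1$ be their sum, reduced by $z^2=z$.
It is quadratic and contains no product of two cell variables.

For $\CorP(\K_m)$, we put the auxiliary variables on free nodes.
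For $\Bell(k,m,v)$, we put one copy of each auxiliary variable at party
$1$ and another at party $2$, each on a free measurement of its own.
By choosing a suitable copy in each product, we can then write $Q_1$ as a
form.
Let $Q_0$ be the sum of all unused variables and of the squares
$(z-z')^2$ over all pairs of copies.
For large $N_0$, the form $Q=Q_1+N_0Q_0$ is nonnegative.
It vanishes exactly when the copies agree, the unused variables are zero
and all the requirements hold.
We call such an assignment a \emph{state}.

A state is determined by a test $\tau\in\Omega$, an accepting witness and
the values of the switches.
Every choice of these gives a state, since by (a) and the definition of a
placement no two variables of one measurement are set to $1$.

Now consider the form
\[
 g=\sum_{\sigma\in H}A_\sigma x_\sigma+N_1Q .
\]
Its value on a state is $a_1\cdots a_k\,A(\tau)\ge0$.
So $g$ is valid when $N_1$ is large, and we can write it as a sum of
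facet-inducing forms.
Let $g'$ be one of the summands, and let $A'\in\RR^H$ list its coefficients
of the monomials $x_\sigma$.
The form $g'$ vanishes wherever $g$ does.
In particular, it vanishes on every state in which a switch is zero or the
test is null.

\begin{cl}\label{cl:value}
On a state with test $\tau$ and $a_1=\dots=a_k=1$, the value of $g'$ is
$A'(\tau)$.
\end{cl}

\begin{quote}
\begin{proof}
Let $\varphi_i$ be the incidence vector of $\{*\}\cup I_i\cup X_i$, where
$*$ is a new symbol.
On a state, \eqref{eq:switch} gives
\begin{gather*}
 a_i=a_i\varphi_i(*),\qquad s_{\rho,i}=a_i\varphi_i(\rho),\\
 s_\rho=\sum_ia_i\varphi_i(\rho),\qquad x_u=\sum_ia_i\varphi_i(u).
\end{gather*}
The other variables do not depend on the switches.

Fix the test and the witness, and sum $(-1)^{k-\sum a_i}g'$ over
$a\in\{0,1\}^k$.
The result is the value we want, because all the other summands vanish.
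Since $g'$ has degree at most $k$, the result is also the coefficient of
$a_1\cdots a_k$ after the substitution above.
Only products of $k$ switch-dependent variables contribute to this
coefficient.
So it equals $\Phi(\varphi_1,\dots,\varphi_k)$ for a $k$-linear function
$\Phi$ that depends on $g'$ alone.
Write $\Phi_u$ for its coefficients.
Then
\[
 \Phi(\varphi_1,\dots,\varphi_k)=\sum_u\Phi_u,
\]
where $u=(u_1,\dots,u_k)$ runs over the tuples with
$u_i\in\{*\}\cup I_i\cup X_i$.
The cell coordinates of the $\varphi_i$ occur only in the cell variables.
Therefore $\Phi_u=A'_\sigma$ whenever $\sigma=\{u_1,\dots,u_k\}$ belongs
to $H$.

It remains to show that $\Phi_u=0$ for the other tuples in the sum.
Order the symbols so that $*$ is below every row and each row is below its
cells, and order tuples coordinatewise.
Given such a tuple $u$, keep in $I_i$ only the row that is or contains
$u_i$ (no row if $u_i=*$).
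Keep in $Z$ only the columns of those $u_i$ that are cells.
The result is again a test.
The $u_i$ other than $*$ lie in different groups, so its $i$th incidence
vector is that of the set of symbols at most $u_i$.
This test is null, and hence $\sum_{u'\le u}\Phi_{u'}=0$.
Every $u'<u$ has an entry that is not a cell.
Induction on the order gives $\Phi_u=0$.
\end{proof}
\end{quote}

By Claim~\ref{cl:value}, $A'$ vanishes on all the roots of $A$, so it is a
multiple of $A$.
The vectors $A'$ of the summands add up to $A$.
Hence one of them is a positive multiple of $A$, and we rescale that
summand.
\end{proof}

\section{Tied arrays: Permutations and juntas}\label{sect:array}

In this section we construct many $k$-dimensional arrays, each of which is
determined by its ties in one fixed family of maximization problems.

Let $b=2^r$ with $r\ge2$.
We identify $[b]$ with the set of subsets of $[r]$, so that a vector
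$x\in\{0,1\}^b$ is a Boolean function of $\xi\subseteq[r]$.
For $T\subseteq[r]$, let $\mu_T(\xi)$ be $1$ if $T\subseteq\xi$ and $0$
otherwise.
These vectors are a basis of $\RR^b$, and M\"obius inversion gives
\[
 x=\sum_T\hat x(T)\mu_T,\qquad
 \hat x(T)=\sum_{\xi\subseteq T}(-1)^{|T\setminus\xi|}x(\xi).
\]
In particular $|\hat x(T)|\le b$.
We call $x$ an \emph{$S$-junta} if $x(\xi)$ depends only on $\xi\cap S$.
In this case $\hat x(T)=0$ unless $T\subseteq S$.
As $x$ runs over the $S$-juntas, $\hat x(S)$ takes every integer value
from $0$ to $\lceil2^{|S|-1}\rceil$.

For a tuple $S=(S_1,S_2,\dots)$ of subsets of $[r]$, we put
$|S|=\sum_i|S_i|$.
We write $T\le S$ if $T_i\subseteq S_i$ for all $i$.
For an array $F\in(\RR^b)^{\otimes k}$ and a $k$-tuple $o$ of vectors,
$F[o]$ denotes the value at $o$ of the $k$-linear function with
coefficients $F$.

A \emph{layer} is a pair $(S,t)$ with $S=(S_1,\dots,S_{k-1})$ and
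$t\in[b]$.
There are $b^k$ layers.
A \emph{point} of the layer is a tuple $o=(x_1,\dots,x_{k-1},y)$ of
vectors in $\{0,1\}^b$ such that $x_i$ is an $S_i$-junta, $y$ has exactly
$t$ ones, and
\[
 \alpha(o)=\prod_{i<k}\hat x_i(S_i)\ge0 .
\]
We put
\[
 K=b^{k-1},\qquad \gamma(t)=3Kt(2b-t),\qquad W_S=(64b^{3k})^{|S|},
\]
and define the \emph{cost} of the point to be the nonnegative integer
\[
 h_{S,t}(o)=W_S\bigl(\alpha(o)^2+\gamma(t)\alpha(o)\bigr).
\]
A point is \emph{optimal} for $F$ if it maximizes $F[o]-h_{S,t}(o)$ in its
layer.
We call $F$ \emph{tied} if $F'=0$ is the only array such that, in each
layer, $F'[o]$ is constant on the points that are optimal for $F$.

\begin{prop}\label{prop:tied}
There is a set $\mathcal F$ of tied arrays with
\[
 \log|\mathcal F|\ge b^k\Bigl(\frac{k+1}2\,r-O(\log r)\Bigr).
\]
\end{prop}

\begin{proof}
Let $N_S\subseteq\{0,\dots,K\}$ be the set of values of $\alpha$ on a layer
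$(S,t)$.
It does not depend on $t$, and it contains $0$ and $1$.
For each $S$ we choose a permutation $\pi$ of $[b]$ and, for each
$t\in[b]$, two consecutive elements $\alpha_t<\alpha'_t$ of $N_S$.
Let $y_t$ be the incidence vector of $\{\pi(1),\dots,\pi(t)\}$.
We construct a tied array $F$ from these choices.

Define $c_S\in\RR^b$ by $c_S\cdot y=F[\mu_{S_1},\dots,\mu_{S_{k-1}},y]$.
The vectors $c_S$ together are a system of linear coordinates for $F$.
A point of the layer $(S,t)$ satisfies
\begin{equation}\label{eq:tri}
 F[o]=\alpha(o)\,c_S\cdot y+\eps(o),\qquad
 \eps(o)=\sum_{T<S}\Bigl(\prod_{i<k}\hat x_i(T_i)\Bigr)c_T\cdot y .
\end{equation}
We define $c_S$ by induction on $|S|$, maintaining
$\|c_S\|_\infty\le5Kb^2W_S$.
Write $W=W_S$.
The function $\eps$ is already determined, and
\[
 |\eps(o)|\le K\cdot K\cdot b\cdot\frac{5Kb^2W}{64b^{3k}}\le\frac W{10}.
\]
For positive $\alpha\in N_S$, let $\eps_t(\alpha)$ be the maximum of
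$\eps(o)$ over the points of $(S,t)$ with $\alpha(o)=\alpha$ and $y=y_t$.
Define $\eps_t(0)$ in the same way, but without the restriction $y=y_t$.
We put
\[
 \delta_t=\frac{\eps_t(\alpha_t)-\eps_t(\alpha'_t)}{\alpha'_t-\alpha_t},
 \qquad
 \theta_t=\alpha_t+\alpha'_t+\frac{\delta_t}W,\qquad\theta_0=0 .
\]
Then $|\delta_t|\le W/5$ and $0\le\theta_t\le2K$.
Since $y_1,\dots,y_b$ are a basis, we may define $c_S$ by
\begin{equation}\label{eq:c}
 c_S\cdot y_t=W(\gamma(t)+\theta_t)\qquad(1\le t\le b).
\end{equation}
Each entry of $c_S$ is a difference of two numbers in $[0,5Kb^2W]$, so the
required bound holds.

Now we find optimal points.
For $1\le t<b$, equation~\eqref{eq:c} gives
\begin{equation}\label{eq:gap}
 c_S(\pi(t))-c_S(\pi(t+1))
 =W(6K+2\theta_t-\theta_{t-1}-\theta_{t+1})\ge W .
\end{equation}
Hence $c_S\cdot y\le c_S\cdot y_t-W$ for every other 0/1 vector $y$ with
$t$ ones.
When $\alpha(o)\ge1$, the term $\eps$ cannot make up for this loss.
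Therefore, for every $\alpha\in N_S$, the maximum of $F[o]-h_{S,t}(o)$
subject to $\alpha(o)=\alpha$ is
\[
 \psi(\alpha)=W\alpha(\alpha_t+\alpha'_t-\alpha)+\alpha\delta_t
 +\eps_t(\alpha),
\]
and for $\alpha\ge1$ it is attained with $y=y_t$.
We have
\[
 \psi(\alpha)-\psi(\alpha_t)=-W(\alpha-\alpha_t)(\alpha-\alpha'_t)
 +(\alpha-\alpha_t)\delta_t+\eps_t(\alpha)-\eps_t(\alpha_t).
\]
This is zero for $\alpha=\alpha'_t$.
Every element of $N_S\setminus\{\alpha_t,\alpha'_t\}$ lies outside the
interval $[\alpha_t,\alpha'_t]$, so for such an element the difference is
at most $-\frac45W|\alpha-\alpha_t|+\frac15W<0$.
Thus the layer has optimal points $o_t$ and $o'_t$ with
$\alpha(o_t)=\alpha_t$ and $\alpha(o'_t)=\alpha'_t$.

Next we check that $F$ is tied.
Let $F'$, with coordinates $c'_S$, satisfy $F'[o_t]=F'[o'_t]$ in every
layer.
If $c'_T=0$ for all $T<S$, then \eqref{eq:tri} gives
$(\alpha'_t-\alpha_t)\,c'_S\cdot y_t=0$ for all $t$.
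This is true also when $\alpha_t=0$, since then $F'[o_t]=0$.
So $c'_S=0$, and $F'=0$ by induction.

Finally we count.
The array determines the choices: \eqref{eq:gap} recovers $\pi$, and the
integer nearest to $\theta_t$ is $\alpha_t+\alpha'_t$, which recovers the
consecutive pair.
We therefore obtain $\prod_S b!\,(|N_S|-1)^b$ arrays.
To bound $|N_S|$, let each $\hat x_i(S_i)$ be either $1$ or a prime that is
at most $2^{|S_i|-1}$.
A product arises from at most $(k-1)!$ such tuples.
By Chebyshev's lower bound on the number of primes,
\[
 \log(|N_S|-1)\ge|S|-O(\log r).
\]
There are $b^{k-1}$ tuples $S$, the average of $|S|$ is $(k-1)r/2$, and
$\log b!\ge b(r-2)$.
The proposition follows.
\end{proof}

For example, let $k=2$ and $b=8$.
Then $|N_S|-1$ equals $1,1,2,4$ for $|S|=0,1,2,3$, and the proof gives
$(32\cdot8!)^8$ tied $8\times8$ matrices.

\section{Many facets and large coefficients}\label{sect:lower}

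To express optimality by tests, we need an extra coefficient for each layer
that stores the optimal value.
An array has as many layers as entries, so this alone would waste half of
the dimension.
We avoid the loss by letting many arrays share these coefficients.
Throughout this section $m$ is sufficiently large.

\subsection{The hypergraph and its placement}

A matching in a hypergraph is \emph{induced} if the union of its edges
contains no other edge.
We put
\[
 L=\lceil\log m\rceil,\qquad q=L^2,\qquad w=\lceil2k\log L\rceil+1 .
\]
Two words of $[q]^w$ are \emph{opposite} if they differ in every position.
We define a hypergraph $G_0$ as follows.
\begin{itemize}
\item For $\CorP(\K_m)$, the nodes are the $B=q^w$ words, and the edges are
 the opposite pairs.
 We order the two ends of each edge arbitrarily.
\item For $\Bell(k,m,v)$, each party has $B=q^{2w}$ nodes, labelled by
 pairs $(z,z')$ of words.
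 Nodes $(z_1,z'_1),\dots,(z_k,z'_k)$ of parties $1,\dots,k$ form an edge if
 $z'_i$ is opposite to $z_{i+1}$ for all $i$ modulo $k$.
\end{itemize}
The next lemma uses the simplest case of the coordinate-flipping
construction of~\cite{AMS}.

\begin{lem}\label{lem:match}
The edges of $G_0$ can be partitioned into induced matchings of size at
least $L^{2k}$.
\end{lem}

\begin{proof}
In the first case, take an edge $\{z,z'\}$ and the $2^w$ words that agree
with $z$ or $z'$ in each position.
Each of them is opposite to exactly one of the others.
So they induce a matching of size $2^{w-1}$, and every edge of this matching
defines the same set of words.

In the second case, let $U\subseteq[w]$ act on an edge by exchanging the
letters of $z'_i$ and $z_{i+1}$ in the positions of $U$, for all $i$ at
once.
Each orbit consists of $2^w$ disjoint edges.
Suppose that for each $i$ we take the node of party $i$ from the image
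under $U_i$.
Then the second word at party $i$ agrees with the first word at party $i+1$
on the symmetric difference of $U_i$ and $U_{i+1}$.
So these nodes form an edge only if all the $U_i$ are equal.
\end{proof}

Let $\mathcal M$ be this partition, and let $b=2^r$ be the largest power of
two that is at most $m/B^{k+3}$.
We make each node of $G_0$ a group with $b$ columns and
\[
 D=(v-1)\left\lfloor\Bigl(1-\frac CL\Bigr)\frac m{Bb}\right\rfloor
\]
rows, where the constant $C$ is chosen below.
Since $\log B=O((\log L)^2)$, we have
\begin{equation}\label{eq:param}
 L^2\le B\le D\le b,\qquad r=\log m-O\bigl((\log\log m)^2\bigr).
\end{equation}

A \emph{block} is a pair $(e,\rho)$, where $e\in E(G_0)$ and $\rho\in[D]^k$
selects a row from each group of $e$.
The coordinates of $A\in\RR^H$ on these rows form an array
$A_{e,\rho}\in(\RR^b)^{\otimes k}$.
The number of edges of $G_0$ is $(1-1/q)^wB^2/2$ in the first case and
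$(1-1/q)^{kw}B^k$ in the second.
In both cases the total number of coordinates in the blocks is
\begin{equation}\label{eq:d0}
 d_0=|E(G_0)|\,D^kb^k=(1-O(1/L))\,d .
\end{equation}

Let $J=|\mathcal M|D^kb^k$, so that $J\le d_0/L^{2k}$.
Let $\nu$ be the least power of two with $\nu^k>J$.
Then $\nu=O(m/L^2)$.
Put $\ell=L^3$.
We obtain $G$ from $G_0$ by adding two disjoint edges on $2k$ new groups.
\begin{itemize}
\item The groups of the first edge have size $1\times\nu$.
 We denote the coordinates of $A$ on this edge by $\beta_j$
 ($0\le j<\nu^k$), where the $k$ digits of $j$ in base $\nu$ give the
 columns.
\item The second edge has one group of size $1\times3\ell$ and $k-1$ groups
 of size $1\times1$.
 We denote its coordinates by $\lambda_i,\lambda'_i,\lambda''_i$
 ($0\le i<\ell$) and call them \emph{weights}.
\end{itemize}

We place each group of $G_0$ on $bD/(v-1)$ measurements of its party, with
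$v-1$ rows sharing each set of $b$ measurements.
The $i$th group of each new edge goes to party $i$, with one measurement for
each cell.
For $\CorP(\K_m)$ we simply use one node for each cell.
At least $Cm/(2L)$ measurements of each party, or nodes of $\K_m$, remain
free.

Let $M'\subseteq M\in\mathcal M$ and $\rho\in[D]^k$, and let $o_e$ be a
$k$-tuple of 0/1 vectors for each $e\in M'$.
Then every expression
\begin{equation}\label{eq:expr}
 \sum_{e\in M'}A_{e,\rho}[o_e]+(\text{at most one }\beta_j)
 +(\text{a sum of distinct weights})
\end{equation}
is the value of a test.
Indeed, for each edge used, we put the relevant row of its $i$th group into
$I_i$ and the relevant columns into $Z$.
Since $M$ is induced, the groups used contain no further edge.
So condition (b) holds and the value has no further terms.
From now on we describe tests by such expressions.

\subsection{Two families of tests}

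The family $\Omega_1$ will give many facets.
We number the quadruples $(M,\rho,S,t)$, where $M\in\mathcal M$,
$\rho\in[D]^k$ and $(S,t)$ is a layer, lexicographically by
$j=0,\dots,J-1$.
The family consists of the following tests.
\begin{enumerate}[({A}1)]
\item For the $j$th quadruple and any points $o_e$ ($e\in M$) of the layer
 $(S,t)$, the test
 \[
  \sum_{e\in M}A_{e,\rho}[o_e]+\beta_j+\sum_{i<\ell}\eta_i\lambda_i ,
 \]
 where $\sum_i\eta_i2^i$ is the binary expansion of
 $\sum_{e\in M}h_{S,t}(o_e)$.
 This number has $O(L^2)$ bits, so $\ell$ digits suffice.
\item The tests $\lambda_i+\lambda'_i$ and $\lambda_i+\lambda''_i$ for
 $i<\ell$, and $\lambda_{i+1}+\lambda'_i+\lambda''_i$ for $i<\ell-1$.
\item The tests $\beta_j$ for $j\ge J$.
\end{enumerate}

The family $\Omega_2$ will give large coefficients.
As in~\cite{Has,AV}, it forces a chain of quantities each of which is a
large multiple of the previous one.
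Here $S=(S_1,\dots,S_k)$ is a $k$-tuple of subsets of $[r]$.
The parity function $\chi_U(\xi)=|U\cap\xi|\bmod2$ has the expansion
$\chi_U=\sum_{\emptyset\ne T\subseteq U}(-2)^{|T|-1}\mu_T$.
We put
\begin{equation}\label{eq:star}
\begin{split}
 c_{e,\rho,S}&=A_{e,\rho}[\mu_{S_1},\dots,\mu_{S_k}],\\
 c^*_{e,\rho,S}&=A_{e,\rho}[\chi_{S_1},\dots,\chi_{S_k}]
 =\sum_{T\le S,\ \text{all }T_i\ne\emptyset}(-2)^{|T|-k}c_{e,\rho,T}.
\end{split}
\end{equation}
We call $S$ \emph{large} if $|S_i|\ge2$ for all $i$.
We number the triples $(S,M,\rho)$ with $S$ large lexicographically by
$j=0,\dots,J'-1$, using an order on the subsets of $[r]$ that extends
inclusion.
Note that $J'\le J$.
The family consists of the following tests.
\begin{enumerate}[({B}1)]
\item For the $j$th triple, with $M=\{e_1,\dots,e_\kappa\}$, the tests
 \[
  \beta_j+c_{e_1,\rho,S},\qquad
  c^*_{e_i,\rho,S}+c_{e_{i+1},\rho,S}\quad(1\le i<\kappa),\qquad
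  c^*_{e_\kappa,\rho,S}+\beta_{j+1}.
 \]
\item The tests $c_{e,\rho,S}$ for all blocks and all $S$ that are not
 large.
\item The tests $\beta_j$ for $j>J'$, and each single weight.
\end{enumerate}

\begin{cl}\label{cl:circuit}
The families $\Omega_1$ and $\Omega_2$ have complexity $O(m/L)$, with an
implied constant that does not depend on $C$.
\end{cl}

The proof is in Appendix~\ref{apdx:circuit}.
Since $|E(G)|\le B^k+2=m^{o(1)}$, we can now fix $C$ so large that
Theorem~\ref{thm:lift} applies to both families.

\subsection{The lower bounds}

\begin{prop}\label{prop:many}
We have $\log f(P)\ge\frac{k+1}2\,d\log m-O(d(\log\log m)^2)$.
\end{prop}

\begin{proof}
For each block, choose any array $F_{e,\rho}$ from the set $\mathcal F$ of
Proposition~\ref{prop:tied}.
Define $A$ by $A_{e,\rho}=-F_{e,\rho}$, $\lambda_i=2^i$,
$\lambda'_i=\lambda''_i=-2^i$, $\beta_j=0$ for $j\ge J$, and
\[
 \beta_j=\sum_{e\in M}\max_o\bigl(F_{e,\rho}[o]-h_{S,t}(o)\bigr)
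\]
for the $j$th quadruple $(M,\rho,S,t)$.
All the tests (A2) and (A3) are roots.
A test (A1) has nonnegative value, and it is a root exactly when each $o_e$
is optimal for $F_{e,\rho}$.

We show that $A$ is rigid for $\Omega_1$.
Let $A'$ vanish on the roots of $A$.
After subtracting a multiple of $A$, we may assume that the weight
$\lambda_0$ of $A'$ is zero.
Then all its weights are zero by (A2).
In a root of type (A1), we may replace one point $o_e$ by any other optimal
point and keep the rest.
Hence, in each layer, $A'_{e,\rho}$ is constant on the points optimal for
$F_{e,\rho}$.
Since $F_{e,\rho}$ is tied, $A'_{e,\rho}=0$.
Now (A1) and (A3) show that all the coordinates $\beta_j$ of $A'$ are zero.
So $A'=0$, as required.

All the vectors $A$ have $\lambda_0=1$, so no two are proportional.
By Theorem~\ref{thm:lift} they lift to different facets.
There are $d_0/b^k$ blocks, and therefore
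\[
 \log f(P)\ge\frac{d_0}{b^k}\log|\mathcal F|
 \ge d_0\Bigl(\frac{k+1}2\,r-O(\log r)\Bigr).
\]
The proposition follows from \eqref{eq:param} and \eqref{eq:d0}.
\end{proof}

\begin{prop}\label{prop:large}
Some facet-inducing form of $P$ has nonzero coefficients $\beta,\beta'$ on
two monomials of degree $k$ such that
$\log|\beta'/\beta|\ge\frac k2\,d\log m-O(d(\log\log m)^2)$.
\end{prop}

\begin{proof}
The $c_{e,\rho,S}$, the $\beta_j$ and the weights are linear coordinates on
$\RR^H$.
Consider the equations $A(\tau)=0$ for all $\tau\in\Omega_2$.
We arrange the coordinates that are not set to zero by (B2) and (B3) in a
chain.
It starts with $\beta_0$, and the $j$th triple appends
$c_{e_1,\rho,S},\dots,c_{e_\kappa,\rho,S},\beta_{j+1}$.
By \eqref{eq:star}, the equations (B1) express each later member of the
chain in terms of earlier ones, with one equation for each member.
So the solutions form a line.
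The solution $A$ with $\beta_0=1$ is thus rigid for $\Omega_2$.

We prove by induction along the chain that, for large $S$,
\begin{equation}\label{eq:growth}
 |c^*_{e,\rho,S}|\ge2^{|S|-k-1}|c_{e,\rho,S}| .
\end{equation}
The left side is the absolute value of the successor of $c_{e,\rho,S}$, and
$|S|-k-1\ge k-1\ge1$.
So by the induction hypothesis, every earlier step from a coordinate $c$ at
least doubles the absolute value.
A step from a coordinate $\beta_j$ preserves it.

Let $T<S$ be large.
From $c_{e,\rho,T}$ to $c_{e,\rho,S}$ there is at least one doubling step
for each block, and there are at least $D$ blocks.
Hence $|c_{e,\rho,T}|\le2^{-D}|c_{e,\rho,S}|$.
This also holds if $T$ is not large, since then $c_{e,\rho,T}=0$.
By \eqref{eq:param} we have $2^D\ge2b^k$.
So the terms with $T<S$ in \eqref{eq:star} add up to at most half of the
term with $T=S$ in absolute value.
This proves \eqref{eq:growth}.

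The average of $|S|$ over all $k$-tuples is $kr/2$, and the fraction of
tuples that are not large is at most $k(r+1)/b$.
Multiplying the inequalities \eqref{eq:growth} along the chain gives
\[
 \log|\beta_{J'}/\beta_0|
 \ge\frac{d_0}{b^k}\sum_{S\text{ large}}(|S|-k-1)
 \ge d_0\Bigl(\frac{kr}2-O(1)\Bigr).
\]
Now we apply Theorem~\ref{thm:lift}, \eqref{eq:param} and \eqref{eq:d0}.
\end{proof}

\section{The number of facets and of tight Bell inequalities}
\label{sect:main}

We now combine the bounds, starting with the cut polytope.

\begin{thm}\label{thm:cut}
As $n\to\infty$,
\begin{align*}
 \log f(\CutP_n)&=\tfrac34n^2\log n+O\bigl(n^2(\log\log n)^2\bigr),\\
 \log\Lambda(\CutP_n)&=\tfrac12n^2\log n+O\bigl(n^2(\log\log n)^2\bigr).
\end{align*}
In particular, with $d=\binom n2$, the inequality $f(\CutP_n)>d^{cd}$ holds
for all large $n$ if $c<3/4$, and fails for all large $n$ if $c>3/4$.
\end{thm}

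\begin{proof}
The upper bounds are Proposition~\ref{prop:upper} with $N=2^{n-1}$.
For the lower bounds, we apply Propositions~\ref{prop:many}
and~\ref{prop:large} to $\CorP(\K_{n-1})$.
The mapping~\eqref{eq:cov} preserves facets, and it multiplies the
coefficient of every edge of $\K_{n-1}$ by $-1/2$.
So it preserves the ratio $\beta'/\beta$.
An integer vector with two nonzero entries in this ratio has an entry of
absolute value at least $|\beta'/\beta|$.
\end{proof}

The polytope $\Bell(k,m,v)$ has $v^{km}$ vertices and dimension
$\Theta(m^k)$, so the same three propositions give the following theorem.

\begin{thm}\label{thm:bell}
Fix $k,v\ge2$, and let $d=((v-1)m+1)^k-1$.
As $m\to\infty$,
\begin{align*}
 \log f(\Bell(k,m,v))&=\tfrac{k+1}2\,d\log m+O\bigl(d(\log\log m)^2\bigr),\\
 \log\Lambda(\Bell(k,m,v))&=\tfrac k2\,d\log m+O\bigl(d(\log\log m)^2\bigr).
\end{align*}
\end{thm}

Permutation and switching generate a group of order $2^{O(n\log n)}$, and
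the relabellings of parties, measurements and outcomes generate a group of
order $2^{O(m\log m)}$.
So the formulas for $f$ also count the inequivalent facets.

The count also shows that facets with small coefficients are rare.
For example, the inequalities $I(G,H)$ of~\cite{AI} have coefficients of
size $O(n)$, and by the next corollary almost no facet of $\CutP_n$ has this
property.

\begin{cor}
Fix $0<\eps<1$.
All but a fraction $o(1)$ of the facets of $\CutP_n$ have an entry of
absolute value greater than $n^{3/2-\eps}$ in their primitive integer normal
vector.
The same holds for $\Bell(k,m,v)$ with the bound $m^{(k+1)/2-\eps}$.
\end{cor}

\begin{proof}
A facet is determined by its outer normal vector, and at most $(2R+1)^d$
integer vectors have all their entries in $[-R,R]$.
We compare this number with Theorems~\ref{thm:cut} and~\ref{thm:bell}.
\end{proof}

Finally we consider two-party inequalities for binary outcomes that involve
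only correlators and no marginals.
The tight ones are the facets of $\CutP(\K_{m,m})$.

\begin{cor}
Both $\CorP(\K_{m,m})$ and $\CutP(\K_{m,m})$ have $m^{(3/2+o(1))m^2}$
facets.
\end{cor}

\begin{proof}
The first polytope is $\Bell(2,m,2)$.
Setting one coordinate of the second to zero contracts an edge.
This gives a face isomorphic to $\CutP(\K_{1,m-1,m-1})$, and hence to
$\CorP(\K_{m-1,m-1})$.
A polytope has at least as many facets as any of its faces, which gives the
lower bound.
The upper bound is Proposition~\ref{prop:upper}.
\end{proof}

\appendix

\section{Proof of Claim~\ref{cl:circuit}}\label{apdx:circuit}

\begin{proof}
The only fact about $D$ that we use is $D\le b$, so the estimates do not
depend on $C$.
We also use that $b=m^{1-o(1)}$ exceeds any fixed power of $L$.

The number of rows and columns is $O(Bb+\nu+\ell)=O(m/L)$.
The witness has $O(L)$ bits.
It names the type of the test and gives in binary those of the parameters
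$M,e,\rho,S,t,i,j$ that apply.
The points $o_e$ are not part of the witness, since they can be read from
$Z$.

First consider the two new edges.
The number $j$ of a quadruple or triple is obtained from its entries by
mixed-radix arithmetic, with $L^{O(1)}$ gates.
For $\Omega_2$ we also need the rank of each $S_i$ among the sets of size at
least two, and a table lookup provides it with $O(bL)$ gates.
Range checks on the witness take $L^{O(1)}$ gates.
To check that the selected columns of the first new edge are the digits of
the required index, we compare each column number with the corresponding
digit.
This takes $O(\nu L)=O(m/L)$ gates and is done only once.
The selections of weights in (A2) and (B3) are checked with $L^{O(1)}$
gates.

Next consider the groups of $G_0$.
For $\Omega_1$ we build one subcircuit for each $M\in\mathcal M$.
For $\Omega_2$ we build one for each $M$ and each position in the list (B1),
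and one for each edge in (B2).
One more subcircuit covers the tests that use no group of $G_0$.
There are $O(B^k)$ subcircuits, and the witness selects the one whose output
is used.

A subcircuit checks that nothing is selected in the groups that its test
does not use.
In each group that is used, it checks that the prescribed row is selected in
the prescribed set $I_i$, and that no other row is selected.
It then performs the applicable operations from the following list on the
vector of selected columns.
\begin{itemize}
\item To check that $x$ is an $S_i$-junta, it compares $x(\xi)$ with
 $x(\xi\setminus\{a\})$ for all $\xi$ and all $a\in\xi\setminus S_i$.
\item It computes $\hat x(S_i)$, or the number of ones of $y$, by adding $b$
 terms from $\{0,\pm1\}$.
\item It compares the vector with $\mu_{S_i}$ or $\chi_{S_i}$, each entry of
 which is computed from $S_i$ with $O(r)$ gates.
\end{itemize}
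All of this takes $O(bL)$ gates for each group.
For (A1), it remains to check that each $y$ has $t$ ones and that
$\alpha(o_e)\ge0$, to compute and add the costs, and to compare the sum with
the selected weights.
These are operations on integers of $O(L^2)$ bits, and they take $L^{O(1)}$
gates for each edge of $M$.

There are $O(B)$ groups, so each subcircuit has size $O(BbL)$.
Their total size is $O(B^{k+1}bL)=O(mL/B^2)=O(m/L)$.
\end{proof}

\end{document}
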